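\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\og}{\overline g}
\newcommand{\oh}{\overline h}
\newcommand{\oG}{\overline G}
\newcommand{\oH}{\overline H}
\newcommand{\oL}{\overline L}
\newcommand{\hLambda}{\widehat\Lambda}
\def\d{{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Ch}{\mathrm{Ch}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
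\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Classification of integrable systems of double ramification type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buryak, Dubrovin, Gu\'er\'e and Rossi call a Hamiltonian of double ramification (DR) type if it satisfies the recursion that governs the DR hierarchy of a cohomological field theory (CohFT). We prove, in any rank, that semisimple dispersionless quantum Hamiltonians of DR type are in bijection with semisimple CohFTs. In the classical case we show that every tau-symmetric deformation of a semisimple principal hierarchy with nondegenerate dispersion is Miura equivalent to the DR hierarchy of a partial CohFT, and is equal to it if it is of DR type. Finally, we settle the remaining parts of the Dubrovin--Liu--Yang--Zhang conjecture on deformations of the Riemann hierarchy. The standard form always exists, but there is an infinite-dimensional family of nontrivial standard deformations with zero dispersion. In particular, the Hodge universality conjecture is false at zero dispersion.
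\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The double ramification (DR) hierarchy \cite{Bur15} is an integrable system of Hamiltonian PDEs attached to a cohomological field theory (CohFT), and it has a natural quantization \cite{BR16b}. Both versions are generated from one Hamiltonian by a recursion \cite{BR16a,BR16b}. Buryak, Dubrovin, Gu\'er\'e and Rossi \cite{BDGR20} took this recursion as the definition of a class of Hamiltonians, said to be of DR type, and proved that each of them belongs to an integrable tau-symmetric hierarchy. The DR/DZ equivalence, which is the other subject of their paper, has since been proved \cite{BLS24,BSS24}. The question of which hierarchies actually come from CohFTs has remained open, see e.g. the introduction to \cite{BH26}.\\

The known results concern rank $1$. In the quantum case, a computation up to order $\hbar^3$ in \cite[Section 5.2]{BDGR20} suggested a bijection between dispersionless Hamiltonians of DR type and rank $1$ CohFTs. In the classical case, Dubrovin, Liu, Yang and Zhang \cite{DLYZ16} conjectured that every tau-symmetric deformation of the Riemann hierarchy has a standard form, that this form is trivial when the dispersion coefficient $a_0$ vanishes, and that it comes from Hodge integrals otherwise. The standard form was constructed for Dubrovin--Zhang hierarchies in \cite[Theorem 8.4]{BDGR20}, and in general, up to terms odd in $\eps$, by Buryak and Rossi \cite{BR25}. Hern\'andez Iglesias \cite{HI26} recently proved the conjecture for $a_0\ne0$. He defers the case $a_0=0$ to a separate paper which, as far as we know, has not appeared.\\

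Our first result, Theorem \ref{theorem:quantum}, is a converse to the quantum DR construction in any rank: \emph{every semisimple dispersionless quantum Hamiltonian of DR type comes from a unique CohFT}. A dependence on $\eps$ only makes this CohFT vary with $\eps^2/\hbar$. In rank $1$ semisimplicity is automatic, and we obtain the bijection suggested in \cite{BDGR20}.\\

Theorem \ref{theorem:classical} is the classical counterpart: \emph{every tau-symmetric deformation of a semisimple principal hierarchy with nondegenerate dispersion is Miura equivalent to the DR hierarchy of a partial CohFT}. For hierarchies of DR type no Miura transformation is needed. This extends the universality theorem of \cite{HI26} from rank $1$ to all ranks.\\

In Theorem \ref{theorem:zero dispersion} we decide the two remaining parts of the conjecture of \cite{DLYZ16}. \emph{The standard form always exists, but the predicted triviality for $a_0=0$ is false.} For instance, there is a tau-symmetric integrable hierarchy with Hamiltonian operator $\d_x$ and
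$$
\oh_1=\int\left(\frac{u^3}{6}+\eps^{18}u_{xx}^9+O(\eps^{20})\right)dx.
$$
Our examples start at order $\eps^{18}$, beyond the order $\eps^{12}$ reached by the computations of \cite{DLYZ16}.\\

We do not treat the non-semisimple case. We also do not classify the classical hierarchies with degenerate dispersion, and we do not claim that the order $\eps^{18}$ is minimal.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Double ramification hierarchy}

In this section we fix the notation, state the results from the literature that we need, and prove two preliminary lemmas.

\subsection{Local functionals}

We follow \cite[Section 2]{BDGR20}. Let $V$ be a vector space with a basis $e_1,\ldots,e_N$ and a nondegenerate symmetric form $\eta$. Differential polynomials are graded by $\deg u^\alpha_s=s$, $\deg\eps=-1$, $\deg\hbar=-2$. Local functionals $\overline f=\int f\,dx$ are differential polynomials modulo constants and the image of $\d_x$. Classical Hamiltonians are local functionals of degree $0$ that do not involve $\hbar$, and quantum ones have degree $\le0$. The \emph{length} of a monomial is its number of factors $u^\alpha_s$. Its \emph{$D$-degree} is its eigenvalue for
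$$
D=\eps\frac{\d}{\d\eps}+2\hbar\frac{\d}{\d\hbar}+\sum_{s\ge0}u^\alpha_s\frac{\d}{\d u^\alpha_s}.
$$
We write $\{f,\og\}:=\hbar^{-1}[f,\og]$ for the rescaled quantum commutator. Explicitly,
\begin{equation}\label{eq:bracket}
\{f,\og\}=\sum_{n\ge1}\frac{(-i\hbar)^{n-1}}{n!}\sum_{r_*,s_*\ge0}\frac{\d^nf}{\d u^{\alpha_1}_{s_1}\cdots\d u^{\alpha_n}_{s_n}}\prod_{k=1}^n\left((-1)^{r_k}\eta^{\alpha_k\beta_k}\right)C^{d_1,\ldots,d_n}(\d_x)\frac{\d^ng}{\d u^{\beta_1}_{r_1}\cdots\d u^{\beta_n}_{r_n}},
\end{equation}
where $d_k=r_k+s_k+1$ and $C^{d_1,\ldots,d_n}(z)$ is a polynomial without constant term. Its coefficients are, up to sign, those of the expansion of $\prod\mathrm{Li}_{-d_k}$ in the functions $\mathrm{Li}_{-j}$. Comparing the poles at $1$, we see that its leading term is
\begin{equation}\label{eq:leading}
\frac{d_1!\cdots d_n!}{j!}z^j,\qquad j=n-1+\sum d_k.
\end{equation}
At $\hbar=0$ we get the Poisson bracket of the operator $\eta\d_x$. The bracket lowers the $D$-degree by $2$, and the operators $\d/\d u^\alpha$ are derivations of it. Functionals of length $1$ are Casimirs. \emph{We omit them from the Hamiltonians that we classify.}

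\subsection{Hamiltonians of double ramification type}\label{subsection:DR type}

Consider the following conditions on a Hamiltonian $\oH$.
\begin{itemize}
\item[(a)] There are differential polynomials $G_{\alpha,p}$, $p\ge-1$, with $G_{\alpha,-1}=\eta_{\alpha\mu}u^\mu$ and
\begin{equation}\label{eq:recursion}
\d_x(D-1)G_{\alpha,p+1}=\{G_{\alpha,p},\oH\}.
\end{equation}
\item[(b)] $\frac{\d\oH}{\d u^1}=\frac12\int\eta_{\mu\nu}u^\mu u^\nu dx$.
\item[(b$'$)] $\frac{\delta\oH}{\delta u^1}-\frac12\eta_{\mu\nu}u^\mu u^\nu$ lies in the image of $\d_x^2$.
\end{itemize}
A quantum Hamiltonian is \emph{of DR type} if it satisfies (a), (b) and $\oG_{1,1}=\oH$. We will not need the last condition. A classical Hamiltonian is of DR type if it satisfies (a) and (b$'$).

Multiplying the vector of series $\sum_pG_{\alpha,p-1}z^p$ by a matrix $1+O(z)$ with entries in $\mbC[[z]]$, we can assume that the $G_{\alpha,p}$, $p\ge0$, have no terms $c_\mu u^\mu$ with $c_\mu\in\mbC$. We also drop their constant terms. We always use this normalized solution, which is determined by $\oH$. For a classical Hamiltonian of DR type, the $\oG_{\alpha,p}$ commute and satisfy $\oG_{1,0}=\frac12\int\eta_{\mu\nu}u^\mu u^\nu dx$, $\oG_{1,1}=\oH$ and $\d\oG_{\alpha,p}/\d u^1=\oG_{\alpha,p-1}$ \cite[Theorem 5.2]{BDGR20}.

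Let $c_{g,n}$ be a CohFT with metric $\eta$ and unit $e_1$, and write $u=\sum_k\hat u_ke^{ikx}$. The dispersionless quantum DR Hamiltonian and the classical DR Hamiltonians are
\begin{align}
\oH^c:=\oG_{1,1}|_{\eps=0}&=(D-2)\sum_{g\ge0,\,n\ge2}\frac{(i\hbar)^g}{n!}\sum_{\sum k_j=0}\int_{\DR_g(k_1,\ldots,k_n)}c_{g,n}(\otimes_j\hat u_{k_j}),\label{eq:qDR}\\
\og_{\alpha,p}&=\sum_{g\ge0,\,n\ge2}\frac{(-\eps^2)^g}{n!}\sum_{\sum k_j=0}\int_{\DR_g(0,k_1,\ldots,k_n)}\lambda_g\psi_1^p\,c_{g,n+1}(e_\alpha\otimes\otimes_j\hat u_{k_j}),\label{eq:cDR}
\end{align}
where unstable terms are omitted. Both $\oH^c$ and $\og_{1,1}$ are of DR type \cite[Theorem 5.5]{BDGR20}. The classical statements do not use the loop axiom, and hold for partial CohFTs as well \cite{BDGR18,BDGR20}.

\subsection{Semisimple case}

Suppose that $\oH$ satisfies (a) and (b). Equation \eqref{eq:recursion} with $p=-1$ says that
\begin{equation}\label{eq:first step}
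(D-1)G_{\alpha,0}=\frac{\delta\oH}{\delta u^\alpha},
\end{equation}
so $\oH$ has no terms of $D$-degree $2$. The cubic part of $\oH|_{\eps=\hbar=0}$ defines a product on $V$ with unit $e_1$. We call $\oH$ \emph{semisimple} if this algebra is isomorphic to $\mbC^N$. Let then $f_1,\ldots,f_N$ be its basis of idempotents and $v^1,\ldots,v^N$ the corresponding coordinates. Latin indices $a,b,c$ refer to this basis. We have $\eta(f_a,f_b)=\theta_a\delta_{ab}$ with $\theta_a\ne0$, and the cubic part is
$$
\oH_0=\sum_a\theta_a\int\frac{(v^a)^3}{6}dx.
$$
Fix pairwise distinct numbers $\xi_1,\ldots,\xi_N$ and set
$$
B_a=\frac{\d}{\d v^a},\qquad\d_a=\sum_{s\ge0}v^a_{s+1}\frac{\d}{\d v^a_s},\qquad B=\sum_aB_a=\frac{\d}{\d u^1},\qquad B_\xi=\sum_a\xi_aB_a,\qquad\d_\xi=\sum_a\xi_a\d_a.
$$
Note that $\d_a=\{\cdot,B_a\oH_0\}$.

For $J\subset\{1,\ldots,N\}$, let $\Lambda_J$ be the span of the integrals of the monomials that involve exactly the fields $v^a$, $a\in J$. A functional is \emph{pure} if it only has components with $|J|=1$. The other components form its \emph{mixed part}. In Fourier variables a monomial of length $n$ becomes a polynomial, its \emph{symbol}, on the hyperplane $k_1+\cdots+k_n=0$. Up to a factor $i$, the operator $\d_a$ multiplies the symbol by the total momentum of the factors $v^a_s$. Therefore $\d_a$ kills pure functionals, while
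\begin{equation}\label{eq:injective}
\text{$\d_\xi$ and $\d_a$, $a\in J$, are injective on $\Lambda_J$ if $|J|\ge2$.}
\end{equation}

For $\gamma\in\mbC^N$, let $\omega^\gamma$ be the partial CohFT with $\omega^\gamma_{g,n}(f_a^{\otimes n})=\theta_a\gamma_a^g$ that vanishes on all other products of idempotents. For $\gamma_a=\theta_a^{-1}$ it is a CohFT, denoted by $\omega$. The group of series $R\in1+z\,\mathrm{End}(V)[[z]]$ with $R(z)R^*(-z)=1$ acts on CohFTs with unit by Givental's sum over stable graphs \cite{PPZ15}. By Teleman's theorem \cite{Tel12}, every CohFT with degree zero part $\omega$ has the form $R.\omega$. The same sum over stable trees defines a partial CohFT $R.\omega^\gamma$ (cf. \cite{ABLR23,BR25}), which agrees with $R.\omega$ in genus $0$.

Let $m\ge1$ and $r^*=(-1)^{m+1}r$. Replacing $R$ by $Re^{rz^m}$ does not change these classes in complex degree $<m$. In degree $m$ it adds a class $\delta_r$ that is linear in $r$ and independent of $R$.

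\begin{lemma}\label{lemma:variation}
If $r$ is not diagonal in the basis $f_a$, then $\int_{\oM_{0,m+3}}\delta_r\ne0$. If $r\ne0$ is diagonal, then $m$ is odd, the replacement does not change the genus $0$ part, and $\delta_r$ is obtained by multiplying $\omega_{g,n}(f_a^{\otimes n})$ by $c_mr_{aa}\Ch_m(\mathbb E)$, with a constant $c_m\ne0$. For $\omega^\gamma$ the last statement holds after multiplication by $\lambda_g$.
\end{lemma}
\begin{proof}
Evaluate $\delta_r$ in genus $0$ on $f_a\otimes f_b^{\otimes(m+2)}$, $a\ne b$. Every term of the graph sum has a vertex carrying both $f_a$ and $f_b$, and so vanishes, except for the one in which $r$ acts on the first leg. This term is $\pm\eta(rf_a,f_b)\psi_1^m$, which proves the first claim. For diagonal $r$, Mumford's formula \cite{Mum83} says that $e^{rz^m}$ multiplies $\omega_{g,n}(f_a^{\otimes n})$ by $\exp(c_mr_{aa}\Ch_m(\mathbb E))$, and this factor is $1$ in genus $0$. Finally, $\lambda_g$ kills the contributions of graphs that are not trees.
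\end{proof}

\subsection{An $\mathfrak{sl}_2$-action in rank $1$}

Let $\cA=\mbC[u,u_1,u_2,\ldots]$, $\Lambda=\cA/(\d_x\cA+\mbC)$ and $B=\d/\d u$. Let $M\subset\Lambda$ be the image of $\mbC[u_1,u_2,\ldots]$. We give $u_s$ the \emph{conformal weight} $s+1$. For $\kappa\in\mbC$ set
$$
S=\frac{\d}{\d u_1},\qquad T^\kappa=\sum_{s\ge0}\d_x^s(uu_1)\frac{\d}{\d u_s}+\frac\kappa2\sum_{s,t\ge0}\frac{(s+1)!(t+1)!}{(s+t+3)!}u_{s+t+3}\frac{\d^2}{\d u_s\d u_t}.
$$
These operators have conformal weights $-2$ and $2$, and $T^\kappa$ commutes with $\d_x$. Since $[B,T^\kappa]=\d_x$, the operators $B$ and $T^\kappa$ commute on $\Lambda$. If a density $k$ does not depend on $u$, then
\begin{equation}\label{eq:S and delta}
\frac{\delta}{\delta u}\int k\,dx\equiv-\d_xSk\pmod{\d_x^2\cA}.
\end{equation}

\begin{lemma}\label{lemma:sl2}
The kernel of $B$ on $\Lambda$ is $M\oplus\mbC\int u\,dx$. The operators $S$ and $T^\kappa$ act on $M$. There the eigenvalues of $T^\kappa S$ are nonnegative and those of $ST^\kappa$ are positive. In particular, $T^\kappa$ is injective on $M$ and $M=\ker S\oplus T^\kappa M$.
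\end{lemma}
\begin{proof}
If $Bf=\d_xg+c$ and $Bg'=g$, then $f-\d_xg'-cu$ does not depend on $u$. This gives the first claim. If $\d_xg$ does not depend on $u$, then $g=g_0+cu$ with $Bg_0=0$, and $S\d_xg=\d_xSg_0+c$. So $S$ acts on $M$.

The operator $f\mapsto T^\kappa f-\d_x(uf)$ preserves $\mbC[u_1,u_2,\ldots]$. Its term of order zero is $-u_1$. Its coefficient of $\d/\d u_s$, $s\ge1$, is $\d_x^s(uu_1)-uu_{s+1}$, whose derivative in $u_1$ is $(s+1)u_s$. Its other coefficients do not involve $u_1$. Hence $ST^\kappa-T^\kappa S=w-1$ on the component $M_w$ of conformal weight $w$, which is finite-dimensional and vanishes for $w<2$. The nonzero eigenvalues of $T^\kappa S$ on $M_w$ are eigenvalues of $ST^\kappa$ on $M_{w-2}$, and we conclude by induction on $w$.
\end{proof}

For $\kappa=0$ this decomposition of $M$ is the one behind the standard forms of \cite{DLYZ16,BR25}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

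\section{Quantum hierarchies of double ramification type}

The goal of this section is the following theorem. We prove it by linearizing the recursion and showing that all solutions of the linear problem come from Givental's group.

\begin{theorem}\label{theorem:quantum}
Let $\oH$ be a semisimple quantum Hamiltonian satisfying \emph{(a)} and \emph{(b)}.
\begin{enumerate}
\item[1.] If $\oH$ does not depend on $\eps$, then $\oH=\oH^c$ for a unique CohFT $c$ with metric $\eta$ and unit $e_1$. Thus $c\mapsto\oH^c$ is a bijection between semisimple CohFTs and semisimple dispersionless quantum Hamiltonians of DR type.
\item[2.] In general $\oH$ is even in $\eps$, and part 1 applies to $\oH|_{\eps^2=\sigma\hbar}$ for every $\sigma\in\mbC$.
\end{enumerate}
\end{theorem}

No nondegeneracy is assumed here. In particular, the locus $a=0$ in the rank $1$ computation of \cite[Section 5.2]{BDGR20} does not reduce to a point: it consists of all CohFTs with $r_1=0$, in the notation used there.

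\subsection{Linearized recursion}

To treat both parts at once, we substitute $\hbar=\nu^2$ and $\eps=\tau\nu$, where $\tau\in\mbC$. Thus $\nu$ has degree $-1$ and $D$-degree $1$, and conditions (a) and (b) are preserved.

The component of $\oH$ of $D$-degree $3$ is $\oH_0+\nu Q$, with $Q$ of length $2$. By \eqref{eq:first step}, the lowest component of $\oG_{a,0}$ is $B_a\oH_0$ plus a Casimir. Integrating \eqref{eq:recursion} gives $\{\oG_{a,0},\oH\}=0$, so $\d_aQ=0$ for all $a$. Hence $Q$ is pure. It contains at most one derivative, so $Q=\sum q_a\int(v^a)^2dx$, and (b) gives $Q=0$.

It follows that $G_{a,p}$ starts in $D$-degree $p+2$, with the solution $G^0_{a,p}$ of the recursion for $\oH_0$. This solution involves only the field $v^a$ and equals $\theta_a(v^a)^{p+2}/(p+2)!$ at $\nu=0$. Suppose that two Hamiltonians as above, with the same $\oH_0$, agree in $D$-degrees $<m+3$, where $m\ge1$. Let $K$ be their difference in $D$-degree $m+3$. Their densities $G_{a,p}$ agree in $D$-degrees $<p+m+2$, and the differences $L_{a,p}$ in $D$-degree $p+m+2$ satisfy
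\begin{equation}\label{eq:linear}
(p+m+2)\d_xL_{a,p+1}=\{L_{a,p},\oH_0\}+\{G^0_{a,p},K\},\qquad L_{a,-1}=0.
\end{equation}
Let $\cK_m$ be the space of functionals $K$ of degree $\le0$ and $D$-degree $m+3$, without terms of length $1$, such that $BK=0$ and \eqref{eq:linear} has a solution.

\subsection{Reduction to rank $1$}

Equation \eqref{eq:linear} with $p=-1$ gives $(m+1)\oL_{a,0}=B_aK$. Integrating the equation with $p=0$, we obtain
\begin{equation}\label{eq:decoupling}
\{B_aK,\oH_0\}=(m+1)\d_aK.
\end{equation}

\begin{lemma}\label{lemma:decoupling}
Let $K$ have degree $\le0$ and $D$-degree $m+3$, where $m\ge0$. Suppose that \eqref{eq:decoupling} holds for all $a$ modulo pure functionals, for the quantum or for the classical bracket. The mixed part of $B_\xi^{m+1}K$ is a $\mbC$-linear combination of the $\binom N2$ functionals $\int v^av^bdx$, $a<b$. If it vanishes, then $K$ is pure. In particular, $K$ is pure if $K|_{\eps=\hbar=0}=0$.
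\end{lemma}
\begin{proof}
The first claim holds because $B_\xi^{m+1}K$ has $D$-degree $2$ and degree $\le0$. The operators $B_\xi$, $\d_\xi$ and $T=\{\cdot,\oH_0\}$ preserve pure functionals and satisfy $[B_\xi,T]=\d_\xi$, $[B_\xi,\d_\xi]=0$. Modulo pure functionals we have $TB_\xi K\equiv(m+1)\d_\xi K$. Applying $B_\xi^j$, we get
$$
TB_\xi^{j+1}K\equiv(m+1-j)\d_\xi B_\xi^jK.
$$
By \eqref{eq:injective}, if $j\le m$ and $B_\xi^{j+1}K$ is pure, then so is $B_\xi^jK$.
\end{proof}

\subsection{Rank $1$ and free fermions}

A pure element of $\cK_m$ is a sum of $N$ solutions of the corresponding problems of rank $1$. To solve these we use the fact that the quantum Riemann hierarchy is a system of free fermions, see e.g. \cite{Dub16}.

\begin{proposition}\label{proposition:rank one}
For $N=1$, we have $\dim\cK_m\le1$ if $m$ is odd, and $\cK_m=0$ if $m$ is even.
\end{proposition}
\begin{proof}
Dividing the Hamiltonians and $\hbar$ by $\theta_1$, we can assume $\theta_1=1$. Everything is homogeneous for $D$, so we lose nothing by specializing $\nu$ so that $-i\hbar=1$. Elements of $\cK_m$ then have conformal weights $\le m+3$.

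Regard $\cA$ as the Heisenberg vertex algebra, with $u(x)u(y)\sim(x-y)^{-2}$ \cite{Kac98}. By \eqref{eq:bracket}, \eqref{eq:leading} and Wick's theorem, for homogeneous $f$ and $g$ the bracket $\{f,\og\}$ equals $g_{(0)}f$ plus terms of lower conformal weight. In particular, the top part of $\{\cdot,\oH_0\}$ is $T:=T^1$.

Take a nonzero element of $\cK_m$, and let $K$ now denote its component of highest conformal weight $w$. By induction $L_p$ has weights $\le w+p-1$, and $G^0_p$ has weights $\le p+2$. We keep the notation $L_p$, $G^0_p$ for the components of exactly these weights. They satisfy \eqref{eq:linear} with the bracket $\{f,\og\}=g_{(0)}f$. It suffices to show that $w=m+3$ and that $K$ lies in a fixed space of the stated dimension.

\emph{Step 1: $w=m+3$ and $SK=0$.} By Lemma \ref{lemma:sl2}, $K$ has a density $k$ independent of $u$. We have $(m+1)L_0=\delta K/\delta u$. The density $G^0_0=u^2/2$ is the Virasoro element, so the skew-symmetry axiom gives $k_{(0)}G_0^0\equiv(w-1)\d_xk$ modulo $\d_x^2\cA$. Using \eqref{eq:S and delta}, we obtain from \eqref{eq:linear} with $p=0$ that
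$$
(m+2)\oL_1=(w-1)K-\frac{1}{m+1}TSK.
$$
Since $\oG^0_1=\int\frac{u^3}{6}dx$, integrating \eqref{eq:linear} with $p=1$ gives $T(\oL_1-K)=0$. As $T$ is injective on $M$, we get $\oL_1=K$, that is,
$$
TSK=-(m+1)(m+3-w)K.
$$
By Lemma \ref{lemma:sl2} this forces $w=m+3$ and $SK=0$.

\emph{Step 2: fermions.} The boson--fermion correspondence \cite[Chapter 5]{Kac98} identifies $\cA$ with the charge zero part of the vertex algebra of two free fermions $\psi^\pm$. Here $u={:}\psi^+\psi^-{:}$, and $u^3/6\equiv\frac12{:}(\d_x^2\psi^+)\psi^-{:}$ modulo $\d_x\cA$. Encode $\d_x^j\psi^+$ by $p^j$ and $\d_x^j\psi^-$ by $(-q)^j$. Then $\cA=\bigoplus_{n\ge0}P_n$, where $P_n$ consists of the polynomials in $p_1,\ldots,p_n,q_1,\ldots,q_n$ that are skew-symmetric in each group of variables. An element of $P_n$ of degree $d$ has conformal weight $n+d$. Wick's theorem gives two rules.
\begin{itemize}
\item The zero mode of $p_1^j\in P_1$ is multiplication by $E_j=\sum_i(p_i^j-q_i^j)$. In particular, $\d_x=E_1$ and $T=E_2/2$.
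\item The operator $B=u_{(1)}$ is the sum of $\sum_i(\d_{p_i}+\d_{q_i})$ and an operator $P_n\to P_{n-1}$.
\end{itemize}
Thus $\Lambda=\bigoplus_{n\ge1}\Lambda^{(n)}$, where $\Lambda^{(n)}=P_n/E_1P_n$. The space $P_n$ is a free module of rank one, generated by the product of the two Vandermonde determinants, over the polynomial ring in $\sum_ip_i^j$ and $E_j$, $1\le j\le n$. Hence the kernel of $T$ on $\Lambda$ is $\Lambda^{(1)}=\mbC[p_1]$, on which $B=d/dp_1$. Moreover,
$$
\Lambda^{(2)}/T\Lambda^{(2)}\cong\mbC[p_1,p_2]^{S_2},
$$
where $1$ has conformal weight $4$ and $B$ induces $\d_{p_1}+\d_{p_2}$.

\emph{Step 3.} The functional $\oG^0_2$ is a nonzero element of $\ker T$ of weight $4$, so it is proportional to $p_1^3$. Integrating \eqref{eq:linear} with $p=2$, we get $E_3K\in T\Lambda$. For $n\ge3$ the elements $E_1,E_2,E_3$ are independent variables, so the components of $K$ in $\Lambda^{(n)}$, $n\ge3$, lie in $T\Lambda$. Since $BK=0$ and $B$ preserves $T\Lambda$, the class $[K]$ of $K$ in $\Lambda^{(2)}/T\Lambda^{(2)}$ is killed by $\d_{p_1}+\d_{p_2}$. It is therefore a multiple of $(p_1-p_2)^{m-1}$, and it is zero if $m$ is even.

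It remains to show that $[K]=0$ implies $K=0$. In that case $K=K_1+TX$ with $K_1\in\Lambda^{(1)}$, and $BK_1=-TBX$ lies in $\Lambda^{(1)}\cap T\Lambda=0$. So $K_1=0$ and $BX\in\Lambda^{(1)}$. Subtracting an element of $\Lambda^{(1)}$ from $X$, we can assume that $BX=0$. As $X$ has weight $m+1\ge2$, it lies in $M$. Now $STX=SK=0$, and $X=0$ by Lemma \ref{lemma:sl2}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:quantum}}

By Lemma \ref{lemma:decoupling} and Proposition \ref{proposition:rank one}, the dimension of $\cK_m$ is at most $\binom N2+N$ for odd $m$, and at most $\binom N2$ for even $m$. These numbers are the dimensions of the spaces of operators $r$ with $r^*=(-1)^{m+1}r$.

The terms of \eqref{eq:qDR} of $D$-degree $2g+n$ involve only the part of $c_{g,n}$ of degree $2g-3+n$. So replacing $R$ by $Re^{rz^m}$ leaves $\oH^{R.\omega}$ unchanged in $D$-degrees $<m+3$, and adds in $D$-degree $m+3$ an element $K_r\in\cK_m$ that is linear in $r$. By Lemma \ref{lemma:variation}, $K_r\ne0$ if $r$ is not diagonal. If $r\ne0$ is diagonal and $m=2g-1$, then $K_r$ has a nonzero term of length $2$. Indeed, in genus $g$ the class $\Ch_{2g-1}(\mathbb E)$ is a nonzero multiple of $\lambda_g\lambda_{g-1}$, and $\int_{\DR_g(k,-k)}\lambda_g\lambda_{g-1}$ is a nonzero multiple of $k^{2g}$ (see \cite{Bur15,BR16b}). Therefore $r\mapsto K_r$ is injective, and hence it is onto $\cK_m$.

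Now $\oH$ agrees with $\oH^\omega$ in $D$-degree $3$. If it agrees with $\oH^{R.\omega}$ in $D$-degrees $<m+3$, then the next difference is some $K_r$, and we remove it by passing to $Re^{rz^m}$. The infinite product converges and gives $\oH=\oH^{R.\omega}$. In particular, $\oH$ is even in $\nu$ for every $\tau$, so the original Hamiltonian is even in $\eps$.

If also $\oH=\oH^c$, then $c$ has degree zero part $\omega$, so $c=R'.\omega$ by Teleman's theorem. If $R^{-1}R'=1+rz^m+\cdots$ with $r\ne0$, the two Hamiltonians differ by $K_r\ne0$ in $D$-degree $m+3$. Hence $R'=R$, and the theorem is proved.\qed

\begin{remark}\label{remark:genus zero}
The same induction works at $\nu=0$. There a pure $K$ with $BK=0$ vanishes, and the operators $r$ with zero diagonal give all solutions of the linear problem. So every semisimple Hamiltonian without $\eps$ and $\hbar$ that satisfies (a) and (b) for the classical bracket is the genus $0$ part of some $\oH^{R.\omega}$.
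\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Classical hierarchies with nondegenerate dispersion}

In this section we classify classical hierarchies. The role of the free fermions is played by $N$ copies of the KdV hierarchy.

\subsection{Tau-symmetric deformations}

Let $F$ be a formal solution of the WDVV equations with metric $\eta$ and unit $e_1$, starting with cubic terms. Its principal hierarchy, calibrated at the origin, is the normalized solution $g^{[0]}_{\alpha,p}$ of the classical recursion \eqref{eq:recursion} for $(D-2)\int F\,dx$ \cite[Remark 5.3]{BDGR20}. A \emph{tau-symmetric deformation} of it \cite{DLYZ16,BDGR18} consists of a Hamiltonian operator $\eta\d_x+O(\eps)$ and densities $h_{\alpha,p}=g^{[0]}_{\alpha,p}+O(\eps)$, $p\ge-1$, of degree $0$. The $\oh_{\alpha,p}$ must commute, the $\oh_{\alpha,-1}$ must be Casimirs, $\oh_{1,0}$ must generate the translations in $x$, and
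$$
\{h_{\alpha,p-1},\oh_{\beta,q}\}=\{h_{\beta,q-1},\oh_{\alpha,p}\},\qquad p,q\ge0.
$$
The \emph{dispersion matrix} $\Gamma$ is defined by writing the $\eps^2$-term of the linear part of the flow of $\oh_{1,1}$ as $\frac{\eps^2}{12}\Gamma u_{xxx}$.

\begin{theorem}\label{theorem:classical}\leavevmode
\begin{enumerate}
\item[1.] If $F$ is semisimple at the origin, then every tau-symmetric deformation of its principal hierarchy with $\det\Gamma\ne0$ is taken by a Miura transformation to the DR hierarchy of a partial CohFT $R.\omega^\gamma$.
\item[2.] Every semisimple classical Hamiltonian of DR type with $\det\Gamma\ne0$ is equal to the Hamiltonian $\og_{1,1}$ of a partial CohFT $R.\omega^\gamma$.
\end{enumerate}
In both cases $\gamma_1,\ldots,\gamma_N$ are the eigenvalues of $\Gamma$.
\end{theorem}

The power of $\eps$ in a classical Hamiltonian is the number of derivatives, so we often set $\eps=1$. We call a functional \emph{dispersive} if it has no terms without derivatives. As in \cite{HI26}, we filter by the KdV grading: in this section the \emph{weight} of $u^\alpha_s$ is $s+2$. The Poisson bracket has weight $-3$.

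\subsection{Infinitesimal deformations of the KdV hierarchy}

Let $N=1$ and $\gamma\ne0$. Let $I_p\in\Lambda$, $p\ge-1$, be the KdV Hamiltonians, of weight $2p+4$, with $I_1=\int\left(\frac{u^3}{6}-\frac{\gamma}{24}u_1^2\right)dx$. They form the DR hierarchy of $\omega^\gamma$ for $\theta_1=1$ \cite{Bur15}. Put $T=\{\cdot,I_1\}$ and $T'=\{\cdot,I_2\}$. Let $Z_w$ be the space of functionals $K$ of weight $w$ with $T'K\in T\Lambda$. Subscripts on $\Lambda$ and $M$ now denote the weight.

The second part of the next proposition is a form of \cite[Theorem 3.2]{HI26}. We give a short proof. Like the one in \cite{HI26}, it starts with the symbolic method (cf. \cite{SW98}). It then uses the bilinear functionals known from generalized $T\overline T$-deformations \cite{SZ17}.

\begin{proposition}\label{proposition:KdV}\leavevmode
\begin{enumerate}
\item[1.] The kernel of $T$ on $\Lambda$ is spanned by the $I_p$, and so contains no nonzero dispersive functional. Moreover, $\ker S\cap TM=0$.
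\item[2.] Let $w\ge7$. The space $(Z_w\cap M)/TM_{w-3}$ has dimension at most $1$, and it vanishes unless $4$ divides $w$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. The symbols of functionals of length $n$ form the polynomial ring in the power sums $\pi_2,\ldots,\pi_n$ of $k_1,\ldots,k_n$. Up to terms of greater length, $T$ is multiplication by a nonzero multiple of $\pi_3$, and $\pi_3\ne0$ for $n\ge3$. So a nonzero element of $\ker T$ has a nonzero term of length $\le2$. Such terms are multiples of $u$ or $u_p^2$, one in each even weight. Hence the $I_p$ span $\ker T$, and $I_p$ has a nonzero quadratic term for $p\ge0$. If $X\in M$ and $STX=0$, then the part of $X$ with fewest derivatives is killed by $ST^0$, so $X=0$ by Lemma \ref{lemma:sl2}.

2. Let $Q_w=Z_w/T\Lambda_{w-3}$, $w\ge6$. Since $[B,T]=0$ and $[B,T']=T$ on $\Lambda$, the operator $B$ maps $Q_{w+2}$ to $Q_w$. The space in the statement embeds into $Q_w$, and its image is killed by $B$. Indeed, if $TX\in M$, then $BX\in\ker T$, and subtracting a multiple of some $I_p$ from $X$ gives $X\in M$.

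We first bound $\dim Q_w$. Let the shortest term of $K\in Z_w$ have length $n$ and symbol $K_n$. If $\pi_3$ divides $K_n$, we can remove this term modulo $T\Lambda$. This is always so for $n\ge5$. Indeed, write $T'K=TL$, where by part 1 we can assume that $L$ has no quadratic term. Comparing the shortest terms shows that $\pi_3$ divides $\pi_5K_n$. Therefore $\dim Q_w$ is at most the total dimension of $\mbC[\pi_2]$ in degree $w-4$, of $\mbC[\pi_2]$ in degree $w-6$, and of $\mbC[\pi_2,\pi_4]$ in degree $w-8$. This means that
\begin{equation}\label{eq:bound}
Q_w=0\quad\text{for odd $w$},\qquad\dim Q_{2l}\le\lfloor l/2\rfloor+1.
\end{equation}

Next we construct a basis of $Q_{2l}$. Let $\rho_i$, $i\ge1$, be the DR density of $I_{i-2}$, and put $\rho_0=1$ and $\rho_i=0$ for $i<0$. Let $\phi_i=(D-1)\rho_{i+1}$. The recursion and the string equation give
$$
T\rho_i=\d_x\phi_i,\qquad B\rho_i=\rho_{i-1},\qquad B\phi_i=\phi_{i-1}+\rho_i.
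$$
The functional $O_{i,j}=\int(\rho_i\phi_j-\rho_j\phi_i)dx$ has weight $2(i+j+1)$, and $BO_{i,j}=O_{i-1,j}+O_{i,j-1}$. Write $T'\rho_i=\d_x\phi_i'$. Then $T'\phi_i=T\phi'_i$, and an integration by parts gives
$$
T'O_{i,j}=T\int(\rho_i\phi_j'-\rho_j\phi_i')dx.
$$
Let $U_l$ be the span of formal symbols $[i,j]=-[j,i]$ with $i,j\ge-1$ and $i+j=l-1$. It has dimension $\lfloor l/2\rfloor+1$. Put $B[i,j]=[i-1,j]+[i,j-1]$, where symbols with an entry $-2$ are zero. We obtain maps $\Phi_l\colon U_l\to Q_{2l}$, $[i,j]\mapsto O_{i,j}$, that commute with $B$.

The kernel of $B$ on $U_l$ is zero for odd $l$. For even $l\ge4$ it is spanned by $\sum_i(-1)^i[i,l-1-i]$, whose image is the class of
$$
2\sum_{i=0}^l(-1)^i\int\rho_i(D-1)\rho_{l-i}\,dx=(D-2)\sum_{i=0}^l(-1)^i\int\rho_i\rho_{l-i}\,dx.
$$
By the recursion, the linear part of $\rho_i$, $i\ge1$, is $\frac{(\gamma/24)^{i-1}}{(i-1)!}u_{2i-2}$. So the quadratic terms of the summands with $0<i<l$ cancel by the binomial formula. What remains in length $2$ is a nonzero multiple of the quadratic term of $I_{l-2}$. Elements of $T\Lambda$ have no quadratic terms, so this class is nonzero.

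The map $\Phi_3$ is injective, because $O_{-1,3}=I_1$ and $O_{0,2}=(D-1)I_1$ are independent and $\Lambda_3=0$. If $\Phi_{l-1}$ is injective, then $\ker\Phi_l\subset\ker B$, so $\Phi_l$ is injective by the previous paragraph. By \eqref{eq:bound}, all $\Phi_l$, $l\ge3$, are isomorphisms. Thus for $l\ge4$ the kernel of $B$ on $Q_{2l}$ has dimension $1$ for even $l$ and $0$ for odd $l$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:classical}}

We prove both parts together. In part 2, $\oh_{\alpha,p}$ denotes the integral of the normalized solution of the recursion. By a \emph{canonical transformation} we mean $\exp(\ad X)$, where $X$ is a local functional of degree $-1$, or a convergent product of such maps. It is a Miura transformation that preserves $\eta\d_x$, the functional $\frac12\int\eta_{\mu\nu}u^\mu u^\nu dx$ and all dispersionless limits.

\subsubsection{Leading terms}

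We can assume that the Hamiltonian operator is $\eta\d_x$ and that
\begin{equation}\label{eq:special}
\oh_{1,0}=\frac12\int\eta_{\mu\nu}u^\mu u^\nu dx,\qquad B\oh_{\alpha,p}=\oh_{\alpha,p-1}.
\end{equation}
In part 2 this holds by Section \ref{subsection:DR type}. In part 1, a Miura transformation $u\mapsto u+O(\eps)$ reduces the operator to $\eta\d_x$ \cite{Get02}. Then the first equation holds, and up to a constant $h_{1,-1}=\eta_{1\mu}u^\mu+\d_xf$ with $\deg f=-1$. Tau-symmetry with $(\beta,q)=(1,0)$ gives $\oh_{\alpha,p-1}=(B+\ad\overline f)\oh_{\alpha,p}$. Conjugation by $\exp(\ad X)$ replaces $\overline f$ by $\overline f-BX$, up to higher order in $\eps$. As $B$ is surjective, we can remove $\overline f$ order by order.

The linear part of the flow of $\oh_{a,0}$ is $\Pi_au_x+O(\eps)$, where $\Pi_a$ is the projector onto $f_a$. That of $\oh_{1,1}=\sum_a\oh_{a,1}$ is $\eps Au_{xx}+\frac{\eps^2}{12}\Gamma u_{xxx}+O(\eps^3)$, with $A^*=-A$. These linear parts commute. Hence $A$ is diagonal, so $A=0$, and then $\Gamma=\mathrm{diag}(\gamma_1,\ldots,\gamma_N)$. The Miura transformations above conjugate linear parts by $1+O(\eps)$, so they did not change $\Gamma$.

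Let $I_{a,p}$ be the DR Hamiltonians of $\omega^\gamma$, that is, $\theta_a$ times the KdV Hamiltonians of the field $v^a$. Put $T_{a,p}=\{\cdot,I_{a,p}\}$ and $T=\sum_aT_{a,1}$, so that $T_{a,0}=\d_a$. We have shown that the lowest weight component of $\oh_{1,1}$ is $\sum_aI_{a,1}$, and that of $\oh_{b,0}$ is clearly $I_{b,0}$. We claim that $\oh_{a,p}-I_{a,p}$ has weights $>2p+4$ for all $p$. Otherwise its lowest component is dispersive and, by commutativity, is killed by all $\d_b$ and by $T$. It is then pure by \eqref{eq:injective}, and zero by Proposition \ref{proposition:KdV}.

By Remark \ref{remark:genus zero} we can choose $R$ so that the DR Hamiltonians $\og_{a,p}$ of $R.\omega^\gamma$ agree with $\oh_{a,p}$ at $\eps=0$. By \eqref{eq:cDR}, the degree $m$ part of the partial CohFT contributes to $\og_{a,p}$ in weight $2p+4+2m$.

Suppose that all $\oh_{a,p}-\og_{a,p}$ have weights $\ge2p+4+j$, where $j\ge1$. We know this for $j=1$. The components $L_{a,p}$ of weight $2p+4+j$ are dispersive. With $K=\sum_aL_{a,1}$, commutativity and \eqref{eq:special} give
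\begin{equation}\label{eq:cocycle}
T_{b,q}L_{a,p}=T_{a,p}L_{b,q},\qquad BL_{a,0}=0,\qquad BK=0.
\end{equation}
We will make all $L_{a,p}$ vanish. For this we may change $R$. In part 1 we may also apply a canonical transformation whose generator $X$ has weight $j+3$ and satisfies $BX=0$. It preserves \eqref{eq:special} and adds $T_{a,p}X$ to $L_{a,p}$.

\subsubsection{Mixed terms}

Consider first part 1. Fix $J$ with $|J|\ge2$, and distinct $a,b\in J$. We claim that the component $L^J_{a,0}$ lies in $\d_a\Lambda_J$. If $|J|\ge3$, this follows from $\d_bL^J_{a,0}=\d_aL^J_{b,0}$, because the symbols of $\d_a$ and $\d_b$ are non-proportional linear forms. If $J=\{a,b\}$, then $\Lambda_J/\d_a\Lambda_J=\Lambda_{\{a\}}\otimes\Lambda_{\{b\}}$. By \eqref{eq:cocycle} the class of $L^J_{a,0}$ is killed by $T_{a,1}$ and $T_{b,1}$, so it is a combination of the $I_{a,p}\otimes I_{b,q}$. Being dispersive, it vanishes.

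Write $L^J_{a,0}=\d_aX_J$. Then $\d_a(L^J_{c,p}-T_{c,p}X_J)=0$, so $L^J_{c,p}=T_{c,p}X_J$ for all $c$ and $p$. Let $X=\sum_JX_J$. Since $BL_{c,0}=0$, all $\d_cBX$ are pure, so $BX$ is pure. Adding a pure functional to $X$, we can assume that $BX=0$. The canonical transformation generated by $-X$ makes all $L_{c,p}$ pure.

In part 2 they are pure already. By \eqref{eq:first step} and \eqref{eq:cocycle}, we have $(D-1)L_{a,0}=B_aK$ and $TL_{a,0}=\d_aK$. Suppose that the mixed part of $K$ is nonzero, and let $K'$ be its part of lowest order in $\eps$. It is homogeneous for $D$, of $D$-degree $m+3$ with $m\ge0$, and it satisfies \eqref{eq:decoupling} modulo pure functionals. Since $K'$ is dispersive, this contradicts Lemma \ref{lemma:decoupling}. So $K$ and the $L_{a,0}$ are pure. Then $\d_aL_{c,p}=T_{c,p}L_{a,0}$ is pure for all $a$, and hence $L_{c,p}$ is pure.

\subsubsection{Final step}

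Now $K=\sum_bK_b$ with $K_b\in\Lambda_{\{b\}}$. By \eqref{eq:cocycle}, $K_b$ lies in the space $Z_{j+6}\cap M$ for the field $v^b$. If $4$ does not divide $j+6$, then $K_b\in TM$ by Proposition \ref{proposition:KdV}.

Suppose that $j+6=4g$, and replace $R$ by $Re^{rz^m}$, where $m=2g-3$ and $r$ is diagonal. By Lemma \ref{lemma:variation}, this does not affect the dispersionless limit or the lower weights, and it keeps the $L_{a,p}$ pure. It changes $K_b$ by $r_{bb}$ times a fixed functional $\Theta_b\in Z_{4g}\cap M$. Up to nonzero rescalings, $\Theta_b$ is the coefficient of $s$ in the Hamiltonian $\og_1$ of the rank $1$ CohFT $\exp(s\,\Ch_{m}(\mathbb E))$. By \cite[Proposition 8.3]{BDGR20}, this coefficient has a density free of $u$ and $u_1$, and its standard density contains $u_2^g$ with the coefficient $(3g-2)\int_{\oM_g}\lambda_g\Ch_{2g-3}(\mathbb E)$. This number is a nonzero multiple of $\int_{\oM_g}\lambda_g\lambda_{g-1}\lambda_{g-2}$, which does not vanish \cite{FP00}. So $\Theta_b$ is a nonzero element of $\ker S$. By Proposition \ref{proposition:KdV} it spans $(Z_{4g}\cap M)/TM_{4g-3}$, and a suitable $r$ again gives $K_b\in TM$ for all $b$.

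In part 1 we now remove $K$ by a canonical transformation with a pure generator. In part 2, condition (b$'$) and \eqref{eq:S and delta} give $SK_b=0$, so $K=0$ by Proposition \ref{proposition:KdV}. In both cases $TL_{a,p}=T_{a,p}K=0$. Since $L_{a,p}$ is pure and dispersive, it vanishes.

This completes the induction on $j$. The changes of $R$ and the canonical transformations converge, because their orders and weights tend to infinity. The theorem is proved.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Deformations of the Riemann hierarchy with zero dispersion}

In this section $N=1$ and $\eta_{1,1}=1$. We recall the conjecture of \cite{DLYZ16}, introduce a residue that detects whether a rational functional is polynomial, and use it to decide the open parts of the conjecture.

\subsection{The Dubrovin--Liu--Yang--Zhang conjecture}

The Riemann hierarchy has the Hamiltonians $\oh_p^{\mathrm R}=\int\frac{u^{p+2}}{(p+2)!}dx$. We write its tau-symmetric deformations in the coordinate $u=h_{-1}$. Normal Miura transformations are those of the form $u\mapsto u+\d_x^2P$. Let $\cP'_k$ be the set of partitions $\lambda$ of $k$ with at least two parts, all of them $\ge2$, and with $\lambda_1=\lambda_2$. Put $u_\lambda=\prod u_{\lambda_i}$. A deformation is in \emph{generalized standard form} if its Hamiltonian operator is $\d_x$ and
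$$
\oh_1=\int\Big(\frac{u^3}{6}-\frac{\eps^2}{24}a_0u_1^2+\sum_{k\ge4}\eps^k\sum_{\lambda\in\cP_k'}\alpha_\lambda u_\lambda\Big)dx,\qquad a_0,\alpha_\lambda\in\mbC.
$$
It is \emph{standard} if only even $k$ occur.

\begin{conjecture}[{\cite{DLYZ16}, \cite[Conjecture 8.1]{BDGR20}}]\label{conjecture}\leavevmode
\begin{enumerate}
\item[1a.] A standard deformation with $a_0=0$ has all $\alpha_\lambda=0$.
\item[1b.] A standard deformation with $a_0\ne0$ is determined by $a_0$ and the $\alpha_{(2^g)}$, $g\ge2$.
\item[2.] Every tau-symmetric deformation is made standard by a unique normal Miura transformation.
\end{enumerate}
\end{conjecture}

Part 1b, and part 2 for $a_0\ne0$, are proved in \cite{HI26}.

\begin{theorem}\label{theorem:zero dispersion}\leavevmode
\begin{enumerate}
\item[1.] Part 1a of Conjecture \ref{conjecture} is false. For arbitrary complex numbers $A_g$, $g\ge9$, there is a standard tau-symmetric deformation with $\oh_1=\int\frac{u^3}{6}dx+O(\eps^{18})$ and $\alpha_{(2^g)}=A_g$ for all $g\ge9$.
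\item[2.] Part 2 of Conjecture \ref{conjecture} is true.
\end{enumerate}
\end{theorem}

By the uniqueness of the standard form, different sequences $(A_g)$ give deformations that are not related by a normal Miura transformation. For $(A_g)\ne0$ they are therefore nontrivial. None of them is equivalent to a Hodge hierarchy, for which $a_0\ne0$. So the Hodge universality conjecture \cite[Conjecture 1.7]{DLYZ16} also fails.

We use three known facts. First, every tau-symmetric deformation is brought to generalized standard form by a unique normal Miura transformation \cite[Theorem 3.8]{BR25}. Second, a commuting deformation of the $\oh^{\mathrm R}_p$ with operator $\d_x$ and $\oh_0=\oh_0^{\mathrm R}$ is tau-symmetric if and only if $B\oh_p=\oh_{p-1}$ for all $p\ge1$ (\cite[Proposition 3.1]{BDGR18}, \cite[Remark 3.3]{BR25}). Third, the functionals $\int u_\lambda dx$ with $\lambda_1=\lambda_2$ form a basis of $M$ (\cite[Lemma 8.2]{BDGR20}, \cite[Lemma 2.3]{BR25}). In particular, in degree $k\ge3$ the kernel of $S$ on $M$ is spanned by the $\int u_\lambda dx$, $\lambda\in\cP'_k$.

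\subsection{Rational functionals and their residues}

Let
$$
\cB=\mbC[u,u_1^{\pm1},u_2,u_3,\ldots],\qquad\cC=\mbC[u,u_2^{\pm1},u_3,u_4,\ldots].
$$
Both rings are graded by degree and by length, where $u_s^{-1}$ has length $-1$. A \emph{rational functional} is an element of $\cB/(\d_x\cB+\mbC)$. The usual formula defines a Lie bracket on rational functionals. Since $\d_x$ increases the order of a pole along $u_1=0$,
\begin{equation}\label{eq:pole}
f\in\cB,\quad\d_xf\in\cA\quad\Longrightarrow\quad f\in\cA.
\end{equation}
So $\Lambda$ is a Lie subalgebra, whose elements we call \emph{polynomial}. Let $T_p=\{\cdot,\oh_p^{\mathrm R}\}$ be the derivative along the flow $u_t=\frac{u^p}{p!}u_1$. Note that $T_1=T^0$. The next lemma is a linear version of quasi-triviality \cite{LZ06}.

\begin{lemma}\label{lemma:bijective}
For $d\ge2$, the operator $T_1$ maps rational functionals of degree $d$ bijectively onto those of degree $d+1$.
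\end{lemma}
\begin{proof}
Let $\zeta_j=(u_1^{-1}\d_x)^ju_1^{-1}$. These elements have degree $-1$, and $\cB=\mbC[u,\zeta_0^{\pm1},\zeta_1,\zeta_2,\ldots]$. The derivation $\nabla=T_1-u\d_x$ satisfies $\nabla u=0$ and $\nabla\zeta_0=-1$, and it commutes with $u_1^{-1}\d_x$. Hence $\nabla=-\d/\d\zeta_0$. A monomial of positive degree contains a negative power of $\zeta_0$, so $\nabla$ is bijective from degree $d-1$ to degree $d$. The same then holds on the cokernel of $u_1^{-1}\d_x$. It remains to note that $T_1\int u_1f\,dx=\int u_1\nabla f\,dx$.
\end{proof}

For $f\in\cB$, substitute for $u,u_1,u_2,\ldots$ the series
$$
U(x)=u+\frac{u_2}{2}x^2+\frac{u_3}{6}x^3+\cdots
$$
and its derivatives. Let $\Res f\in\cC$ be the coefficient of $x^{-1}$ in the result. In other words, $\Res f$ is the residue of $f\,dx$ at a nondegenerate critical point of the function $u(x)$. The map $\Res$ is well defined on rational functionals and kills polynomial ones. It commutes with $\d/\d u$, preserves the length, and lowers the degree by $1$. For a polynomial $W$ in $u_2,u_3,\ldots$ we have
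\begin{equation}\label{eq:section}
\Res\frac{Wu_2}{u_1}=W.
\end{equation}

Define a local coordinate $z$ by $U=u+u_2z^2/2$ and $x=z+\sum_{j\ge2}x_jz^j$. Then $x_j$ equals $-\frac{u_{j+1}}{(j+1)!\,u_2}$ plus a polynomial in $u_3/u_2,\ldots,u_j/u_2$. It has length $0$ and degree $j-1$. Put $y_j=-2^jj!\,x_{2j}/u_2^j$, which has length $-j$ and degree $-1$. We obtain
$$
\cC=\cC_0[y_1,y_2,\ldots],\qquad\cC_0:=\mbC[u,u_2^{\pm1},x_3,x_5,\ldots].
$$

\begin{lemma}\label{lemma:residue}\leavevmode
\begin{enumerate}
\item[1.] A rational functional of degree $d\ge2$ with zero residue is polynomial.
\item[2.] We have $\Res\circ T_p=\widehat T_p\circ\Res$, where $\widehat T_p=\sum_{j=1}^p\frac{u^{p-j}}{(p-j)!}\frac{\d}{\d y_j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a deformation $U+t\varphi$, where $\varphi$ is a power series in $x$ and $t^2=0$. Residues are invariant under translations of $x$. So the coefficient of $x^{-1}$ in $f(U+t\varphi)$ is the value of $\Res f$ on the jet of $U+t\varphi$ at its critical point.

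1. Let $\Res f=0$ and $E=\delta\overline f/\delta u$. By the above, $\varphi E(U)$ has zero residue for every $\varphi$, so $E(U)$ has no pole. If $E=P/u_1^k$ with $P\in\cA$, then $E(U)=P|_{u_1=0}\,u_2^{-k}x^{-k}+O(x^{1-k})$. Hence $E\in\cA$. Integrating by parts in the identity
$$
\sum_{s\ge0}\d_x^s(xu_1)\frac{\d f}{\d u_s}=x\d_xf+d\cdot f,
$$
we get $(d-1)f=xu_1E+\d_x(g_0+xg_1)$ with $g_0,g_1\in\cB$. The coefficient of $x$ gives $\d_xg_1=-u_1E$, so $g_1\in\cA$ by \eqref{eq:pole}. The remaining terms give $(d-1)f=g_1+\d_xg_0$.

2. Let $\chi(u)=u^p/p!$. The function $U+t\chi(U)U'$ takes the value $u+u_2z^2/2$ at the point $x(z)-t\chi(u+u_2z^2/2)$. So this deformation fixes $u$, $u_2$ and all $x_{2j+1}$, and it adds $t\chi^{(j)}(u)$ to $y_j$.
\end{proof}

\subsection{Construction of the counterexamples}

We prove part 1 of Theorem \ref{theorem:zero dispersion}. We look for the hierarchy in the form
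$$
\oh_p=\exp(\ad Y)\,\oh_p^{\mathrm R},\qquad Y=\sum_{k\ge18}\eps^kY_k,
$$
where $Y_k$ is a rational functional of degree $k-1$ such that
\begin{equation}\label{eq:slope}
BY_k=0\quad\text{and all terms of $Y_k$ have length}\ \ge2+k/3.
\end{equation}
For any such $Y$, the $\oh_p$ commute, $\oh_0=\oh_0^{\mathrm R}$ and $B\oh_p=\oh_{p-1}$. We choose the $Y_k$ inductively so that the $\oh_p$ are polynomial.

The coefficient of $\eps^k$ in $\oh_p$ is $T_pY_k+N_p$, where $N_p$ depends only on the $Y_j$ with $j<k$. We have $N_0=0$ and $BN_p=N_{p-1}$. The bracket of terms of lengths $n_1$ and $n_2$ has length $n_1+n_2-2$. So $N_p$ has degree $k$ and lengths $\ge p+2+k/3$.

Suppose that all $\oh_p$ are polynomial in orders $<k$. By commutativity $T_qN_p-T_pN_q$ is polynomial, and therefore
\begin{equation}\label{eq:closed}
\widehat T_q\Res N_p=\widehat T_p\Res N_q.
\end{equation}
Let $\sigma_p=\Res N_p|_{u=0}$, so that $\Res N_p=\sum_{j=1}^p\frac{u^{p-j}}{(p-j)!}\sigma_j$. The degree of a monomial in $u_2^{\pm1},u_3,\ldots$ is at least twice its length, so $\sigma_p=0$ for large $p$. At $u=0$, equation \eqref{eq:closed} says that the form $\sum_p\sigma_p\,dy_p$ is closed in the variables $y_*$. Let $W$ be its primitive that vanishes at $y_*=0$. Then $W$ does not depend on $u$, and
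$$
\widehat T_pW=\Res N_p\quad\text{for all $p$}.
$$
Moreover, $W$ has degree $k-2$ and lengths $\ge2+k/3$.

The key point is that $W$ has no pole at $u_2=0$. Indeed, let $u_2^e\prod u_{s_i}$, with all $s_i\ge3$, be a monomial of $W$, and let $n$ be its length. Then
$$
e\ \ge\ e-\sum(s_i-3)=3n-(k-2)\ \ge\ 8.
$$
So $Y_k=-\int\frac{Wu_2}{u_1}dx$ is a rational functional, and it satisfies \eqref{eq:slope}. By \eqref{eq:section} and Lemma \ref{lemma:residue}, all $T_pY_k+N_p$ have zero residue, and so are polynomial.

We make two more adjustments. The functional $T_1Y_k+N_1$ is killed by $B$, so it lies in $M=\ker S\oplus T_1M$. This decomposition respects degree and length. So we can add to $Y_k$ an element of $M$ satisfying \eqref{eq:slope} and achieve $T_1Y_k+N_1\in\ker S$. If $k=2g$, we can also add to $Y_k$ any multiple of $\int\frac{u_2^g}{u_1}dx$. Its length $g-1$ satisfies \eqref{eq:slope} precisely when $g\ge9$. Its residue $u_2^{g-1}$ lies in $\cC_0$, so polynomiality is preserved. Finally,
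$$
T_1\int\frac{u_2^g}{u_1}dx=(3g-2)\int u_2^g\,dx,
$$
so we can arrange that $\alpha_{(2^g)}=A_g$.

We obtain a tau-symmetric deformation in generalized standard form with the required coefficients. It is standard by the argument of the next subsection.

\subsection{Existence of the standard form}

To finish the proof of Theorem \ref{theorem:zero dispersion}, it suffices to show that every tau-symmetric deformation in generalized standard form is even in $\eps$.

Suppose not, and let $k$ be the least odd number such that the coefficients $L_p$ of $\eps^k$ in $\oh_p$ are not all zero. Functionals of degree $1$ vanish, so $k\ge3$. We have $L_1\in\ker S\subset M$. Since $BL_p=L_{p-1}$, all $L_p$ are polynomial in $u$. By the minimality of $k$, commutativity in order $\eps^k$ reads $T_qL_p=T_pL_q$.

By Lemma \ref{lemma:bijective}, $L_1=T_1Y$ for a rational functional $Y$ of degree $k-1$. The injectivity of $T_1$ gives $L_p=T_pY$ for all $p$, and also $BY=0$. By Lemma \ref{lemma:residue}, $\Res Y$ is killed by all $\widehat T_p$, so it lies in $\cC_0$. But the generators of $\cC_0$ have even degree, while $\Res Y$ has the odd degree $k-2$. So $\Res Y=0$. Thus $Y$ is polynomial, and $Y\in M$. Now $ST^0Y=SL_1=0$, and Lemma \ref{lemma:sl2} gives $Y=0$. Hence all $L_p$ vanish, a contradiction. Theorem \ref{theorem:zero dispersion} is proved.\qed

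\end{document}
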